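\documentclass[12pt]{article}

\usepackage{amsfonts, amsmath, amsthm, amssymb}

\newcommand{\capa}{\operatorname{cap}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\tr}{\operatorname{tr}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\title{Algebraic integers in intervals of length four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We count the algebraic integers of degree at most $D$ that lie, with all their conjugates, in a real interval of the critical length~$4$.
If the endpoints are integers, their number has order $D^2$ by Kronecker's theorem.
We prove that it is $O(D^2\ln D)$ for every interval of length~$4$, and for every finite union of plane continua of total capacity one.
For almost every interval of length~$4$ the number is only $O(D^{11/6+\varepsilon})$, and the intervals for which it is $D^{2+o(1)}$ form a set of Hausdorff dimension zero.
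We also show that, up to integer translations, there are only polynomially many totally real algebraic integers of degree at most $D$ and span at most~$4$.
\end{abstract}

\section{Introduction and main results}

\subsection{Basic definitions}

An algebraic integer lies \emph{totally} in a set $E\subset\mathbb{C}$ if all roots of its minimal polynomial belong to $E$.
Let $\mathcal{P}(D,E)$ be the set of monic irreducible polynomials $P\in\mathbb{Z}[z]$ of degree at most $D$ with all roots in $E$. Put
\[
N(D,E) := \#\mathcal{P}(D,E), \qquad
\Omega(D,E) := \sum_{P\in\mathcal{P}(D,E)} \deg P .
\]
Thus $\Omega(D,E)$ counts the algebraic integers of degree at most $D$ lying totally in $E$, and $N(D,E)$ counts their complete sets of conjugates.

The \emph{span} of a polynomial with only real roots is the distance between its extreme roots.
A \emph{continuum} is a compact connected subset of $\mathbb{C}$ with more than one point.
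We write $\capa E$ for the logarithmic capacity; an interval $I$ of length $|I|$ has capacity $|I|/4$.
The symbol $\dim$ stands for the Hausdorff dimension, and
\[
I_x := [x,x+4], \qquad x\in\mathbb{R}.
\]

The parameter $D\ge 2$ is real. The constants implied by $\ll$ and $O(\cdot)$ are absolute unless a dependence is shown by a subscript.

\subsection{Background}

Koleda \cite{Koleda} found the asymptotic number of real algebraic integers of fixed degree and large height in an arbitrary interval, the other conjugates being free.
If all the conjugates must lie in the interval, then each degree contributes finitely many numbers, and the degree takes over the role of the height.
In this form the distribution problem is classical, and the answer depends on the length of the interval.

\begin{theorem}[\cite{Schur,Robinson62,Ennola,Kronecker}]\label{thm-classical}
Let $I\subset\mathbb{R}$ be a compact interval.

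A) If $|I|<4$, then only finitely many algebraic integers lie totally in $I$.

B) If $|I|>4$, then algebraic integers of every sufficiently large degree lie totally in $I$.

C) The algebraic integers lying totally in $[-2,2]$ are the numbers $2\cos \pi r$ with $r\in\mathbb{Q}$.
\end{theorem}

Part C and the distribution of the values of Euler's function \cite{Bateman} give
\begin{equation}\label{eq-kron}
N(D,I_x)\sim 2A D, \qquad \Omega(D,I_x)\sim A D^2 \qquad (x\in\mathbb{Z}),
\end{equation}
where $A=\zeta(2)\zeta(3)/\zeta(6)$.
Fekete \cite{Fekete} and Fekete and Szeg\H{o} \cite{FeketeSzego} showed that for general compact sets the dividing line is capacity one.

The critical case is open. Robinson \cite{Robinson62} raised the question whether $I_x$ contains infinitely many complete sets of conjugates when $x\notin\mathbb{Z}$; see also Serre \cite[\S1.6]{Serre}.
Work on it has been largely computational.
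Irreducible polynomials of span less than~$4$ that do not come from Part~C have been found in degrees up to~$18$, see \cite{Robinson64,CDS,FRW,EMRS}.
As far as we know, no upper bound for $\Omega(D,I_x)$ polynomial in $D$ has been available for any $x\notin\mathbb{Z}$.
Nor was any interval of length~$4$ known to contain asymptotically fewer algebraic integers than $[-2,2]$.
Kronecker's argument is of no help here, since it depends on the integer Chebyshev polynomials, which map $[-2,2]$ to itself.

\subsection{Main results}

Our first theorem shows that the growth in \eqref{eq-kron} is the largest possible at capacity one, up to a logarithm. It requires no smoothness and no arithmetic structure of the set.

\begin{theorem}\label{thm-main}
Let $E$ be a union of $m$ disjoint continua, each of capacity at least $\kappa>0$, and let $\capa E=1$.
Then for all $D\ge D_0(m,\kappa)$
\begin{equation}\label{eq-main}
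N(D,E)\le 60\,D\ln D, \qquad \Omega(D,E)\le 60\,D^2\ln D .
\end{equation}
In particular, \eqref{eq-main} holds with an absolute $D_0$ for all intervals of length~$4$ and all closed discs of radius~$1$.
\end{theorem}

{\sc Remark 1.}
Some restriction on the components of $E$ is necessary.
Consider the polynomials $z^n+2q(z)$, where $q$ has coefficients $0$ and $1$, $q(0)=1$ and $\deg q\le n/2$.
They are irreducible by Eisenstein's criterion, and their roots satisfy $|z|\le (n+2)^{2/n}$.
Adding all these roots to the closed unit disc gives a compact set $E$ of capacity one with $N(n,E)\ge 2^{\lfloor n/2\rfloor}$.

\begin{corollary}\label{cor-all}
Let $E$ be as in Theorem~\ref{thm-main} and $n\ge2$. The number of monic integer polynomials of degree $n$, irreducible or not, with all roots in $E$ is at most $\exp\big(O_E(\sqrt{n\ln n})\big)$.
\end{corollary}

For intervals, the bound persists slightly beyond the critical length. Put
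\begin{equation}\label{eq-w}
w(D) := D^{-5/3}(\ln D)^{-2}.
\end{equation}

\begin{theorem}\label{thm-window}
Every interval $I$ with $|I|\le 4+w(D)$ satisfies
\[
N(D,I)\ll D\ln D .
\]
Consequently, up to translations by integers, there are $O(D^{8/3}\ln^3 D)$ monic irreducible integer polynomials of degree at most $D$ with only real roots and with span at most~$4$.
\end{theorem}

The next theorem says that a typical interval of length~$4$ falls short of Kronecker's by a power of $D$.

\begin{theorem}\label{thm-metric}
We have
\begin{equation}\label{eq-mean}
\int_0^1 \Omega(D,I_x)\,dx \ll D^{11/6}\ln^2 D .
\end{equation}
For almost all $x\in\mathbb{R}$,
\[
\Omega(D,I_x)\ll_x D^{11/6}\ln^4 D, \qquad N(D,I_x)\ll_x D^{5/6}\ln^4 D .
\]
\end{theorem}

To measure the exceptional intervals, define the growth exponents
\[
\underline\omega(x):=\liminf_{D\to\infty}\frac{\ln\Omega(D,I_x)}{\ln D}, \qquad
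\overline\omega(x):=\limsup_{D\to\infty}\frac{\ln\Omega(D,I_x)}{\ln D}.
\]
Both equal $2$ for integer $x$. By the theorems above, $\overline\omega(x)\le 2$ for all $x$, and $\overline\omega(x)\le 11/6$ for almost all $x$.

\begin{theorem}\label{thm-dim}
For $11/6\le\theta\le2$,
\[
\dim\{x:\overline\omega(x)\ge\theta\}\le\frac{11}{3\theta}-1, \qquad
\dim\{x:\underline\omega(x)\ge\theta\}\le\frac{2-\theta}{\theta-5/3}.
\]
In particular, the set of $x$ with $\Omega(D,I_x)=D^{2+o(1)}$ has Hausdorff dimension zero.
\end{theorem}

{\sc Remark 2.}
By Theorem~\ref{thm-metric}, for almost every interval of length~$4$ at most $D^{5/6+o(1)}$ of the degrees up to $D$ occur at all. In any longer interval every large degree occurs.

\medskip

{\sc Remark 3.}
These results do not answer Robinson's question. We do not prove that $\Omega(D,I_x)$ is bounded for any $x$, and we have no reason to think that the exponent $11/6$ is sharp.

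\subsection{Related results and methods}

Above the critical capacity, Smith \cite{Smith} determined the possible limit distributions of conjugates.
Counting results in large degree were obtained by Calegari and Huang \cite{CalegariHuang} and by Orloski and Talebizadeh Sardari \cite{OrloskiSardari}.
They concern quantities on the scale $\exp(cD^2)$ and do not detect polynomial growth.
For the unit circle, Boyd and Montgomery \cite{BoydMontgomery} showed that the number in Corollary~\ref{cor-all} is $\exp((c+o(1))\sqrt n)$ with $c>0$. So the corollary is also sharp up to the logarithm.

Our proofs use three known ingredients.
The first is that the integrality of the discriminant bounds the logarithmic energy of a set of conjugates. This goes back to Schur and Fekete, and we use the smoothed form familiar from quantitative equidistribution \cite{FRL,Pritsker}.
The second is a divisibility property of power sums. Related congruences underlie the work of Dobrowolski \cite{Dobrowolski} and Dimitrov \cite{Dimitrov} on algebraic integers near the unit circle.
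The third is a bound for spherical codes (Lemma~\ref{lm-code}).

Comparing an integer determinant with a capacity is an idea of P\'olya and Fekete. The point here is to form the determinant from many \emph{different} minimal polynomials.
We attach to each polynomial a vector of squared length $O(D\ln D)$.
The divisibility of power sums forces the Gram determinant of $J$ such vectors to be at least about $J!$, and so $J\ll D\ln D$.

\subsection{Outline of the paper}

Section~\ref{sec-aux} collects three algebraic lemmas.
Theorem~\ref{thm-main} and Corollary~\ref{cor-all} are proved in Section~\ref{sec-main}, the only place where potential theory is needed.
Section~\ref{sec-int} deals with intervals and is independent of Section~\ref{sec-main}.
For an interval longer than~$4$, the determinant argument bounds only the dimension of the space spanned by suitably truncated vectors. We pass from this dimension to the number of vectors by using resultants to bound the angles between them.

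\section{Preliminary lemmas}\label{sec-aux}

Let $\mathbf{e}_1,\dots,\mathbf{e}_J$ be the standard basis of $\mathbb{R}^J$.

\begin{lemma}\label{lm-det}
Let $q$ be a quadratic form on $\mathbb{R}^J$. Let $\phi_1,\dots,\phi_T$ be linear forms with rational coefficients whose only common zero is the origin.
Put $V_0=\mathbb{R}^J$ and $V_t=\{\phi_1=\dots=\phi_t=0\}$. Suppose that for each $t=1,\dots,T$:

a) $\phi_t$ takes integer values on $V_{t-1}\cap\mathbb{Z}^J$;

b) $q(\mathbf{a})\ge c_t\,\phi_t(\mathbf{a})^2$ for all $\mathbf{a}\in V_{t-1}$, where $c_t>0$.

\noindent Then the set $\mathcal{T}=\{t: V_t\ne V_{t-1}\}$ has $J$ elements, and
\[
\prod_{t\in\mathcal{T}}c_t\le\prod_{i=1}^J q(\mathbf{e}_i).
\]
\end{lemma}

\begin{proof}
At each $t\in\mathcal{T}$ the dimension drops by one, and $V_T=\{0\}$. So $\#\mathcal{T}=J$.
Every nonzero vector lies in some $V_{t-1}\setminus V_t$, so $q$ is positive definite by~b).

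Let $t\in\mathcal{T}$. The subspace $V_{t-1}$ is rational, so $\phi_t(V_{t-1}\cap\mathbb{Z}^J)$ is a nonzero subgroup of $\mathbb{Z}$.
Choose $\mathbf{b}_t\in V_{t-1}\cap\mathbb{Z}^J$ that is mapped to a generator.
The vectors $\mathbf{b}_t$ form a basis of $\mathbb{Z}^J$, and those with index greater than $t$ span $V_t$.
For every $\mathbf{v}\in V_t$,
\[
q(\mathbf{b}_t-\mathbf{v})\ge c_t\,\phi_t(\mathbf{b}_t)^2\ge c_t .
\]
Gram--Schmidt orthogonalization in decreasing order of $t$ now gives $\det q\ge\prod_{t\in\mathcal{T}}c_t$.
Hadamard's inequality gives $\det q\le\prod_i q(\mathbf{e}_i)$.
\end{proof}

For distinct monic irreducible $P_1,\dots,P_J\in\mathbb{Z}[z]$, define linear forms with integer coefficients by
\begin{equation}\label{eq-sigma}
\sigma_k(\mathbf{a}) := \sum_{i=1}^J a_i\sum_{P_i(\alpha)=0}\alpha^k, \qquad k=0,1,2,\dots
\end{equation}
In particular, $\sigma_0(\mathbf{a})=\sum_i a_i\deg P_i$.

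\begin{lemma}\label{lm-newton}
A) If $k\ge1$, $\mathbf{a}\in\mathbb{Z}^J$ and $\sigma_j(\mathbf{a})=0$ for $1\le j<k$, then $k$ divides $\sigma_k(\mathbf{a})$.

B) If $M\ge\sum_i\deg P_i$, then the only common zero of $\sigma_0,\dots,\sigma_{M}$ is the origin.
\end{lemma}

\begin{proof}
The power series
\[
\prod_{i=1}^J\ \prod_{P_i(\alpha)=0}(1-\alpha y)^{a_i}=\exp\Big(-\sum_{j\ge1}\frac{\sigma_j(\mathbf{a})}{j}\,y^j\Big)
\]
belongs to the multiplicative group $1+y\mathbb{Z}[[y]]$. In Part~A its coefficient of $y^k$ is $-\sigma_k(\mathbf{a})/k$.
Part~B follows from the Vandermonde determinant, because the roots of $P_1\cdots P_J$ are distinct.
\end{proof}

Rankin \cite{Rankin} showed that $\mathbb{R}^r$ contains at most $2r$ unit vectors with pairwise nonpositive inner products.
A linear bound persists when the inner products are at most a small multiple of $r^{-2/3}$. This fact is due to I.~Balla, in his work on Tiet\"av\"ainen's conjecture for binary codes. We include a proof of the version we need.

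\begin{lemma}\label{lm-code}
A family of unit vectors in $\mathbb{R}^r$ with pairwise inner products at most $\frac18 r^{-2/3}$ has fewer than $4r$ members.
\end{lemma}

\begin{proof}
Suppose there are $4r$ such vectors, and let $\Gamma$ be their Gram matrix.
Put $\varepsilon=\frac18r^{-2/3}$, and let $H$ be the matrix with entries $\Gamma_{ij}-\varepsilon$. Denote its eigenvalues by $\lambda_1\ge\dots\ge\lambda_{4r}$.

The matrix $\Gamma-H$ is positive semidefinite, of rank one and of norm $4r\varepsilon$. The matrix $\Gamma$ is positive semidefinite of rank at most $r$. Therefore
\[
\lambda_{r+1}\le0,\qquad \lambda_{4r-1}\ge0,\qquad \lambda_{4r}\ge-4r\varepsilon=-\tfrac12r^{1/3}.
\]
In particular, $\lambda_1+\dots+\lambda_r\ge\tr H=4r(1-\varepsilon)\ge\frac72r$. By convexity,
\[
\sum_{j=1}^r\max(\lambda_j-1,0)^3\ge\left(\tfrac52\right)^3r .
\]
All entries of $\mathrm{Id}-H$ are nonnegative, so the trace of its cube is nonnegative.
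But $(1-\lambda)^3\le1-\max(\lambda-1,0)^3$ for $\lambda\ge0$, and hence
\[
\sum_{j=1}^{4r}(1-\lambda_j)^3\le\left(1+\tfrac12r^{1/3}\right)^3+4r-\left(\tfrac52\right)^3r
\le\left(\tfrac{27}8+4-\tfrac{125}8\right)r<0 .
\]
This is a contradiction.
\end{proof}

\section{Proving Theorem \ref{thm-main}}\label{sec-main}

Let $E=E_1\cup\dots\cup E_m$ be as in Theorem~\ref{thm-main}; note that $\kappa\le1$.
Let $G$ and $G^{(j)}$ be the components containing $\infty$ of the complements of $E$ and $E_j$ in the Riemann sphere.
Then $G\subset G^{(j)}$, and $G^{(j)}$ is simply connected.
Let $g$ be the Green function of $G$ with pole at $\infty$, extended by zero outside $G$.
Since $\capa E=1$, we have $g(z)=\ln|z|+o(1)$ at infinity.
The standard facts of potential theory used below can be found in \cite{Ransford}.

\subsection{Two estimates for the Dirichlet integral}

\begin{lemma}\label{lm-green}
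For all $z\in\mathbb{C}$ we have $\kappa\, g(z)^2\le\dist(z,E)$.
\end{lemma}

\begin{proof}
Let $z\in G$ and $a\in E_j$.
Let $\psi(\xi)=\kappa_j\xi+O(1)$, where $\kappa_j=\capa E_j$, map $\{|\xi|>1\}$ conformally onto $G^{(j)}$.
Write $z=\psi(\xi)$. The monotonicity of Green functions gives $g(z)\le\ln|\xi|$.
The function $f(y)=\kappa_j/(\psi(1/y)-a)=y+\cdots$ is univalent in the unit disc.
By Koebe's growth theorem, $|f(y)|\le|y|(1-|y|)^{-2}$. Hence
\[
|z-a|\ge\kappa_j\frac{(|\xi|-1)^2}{|\xi|}=4\kappa_j\sinh^2\frac{\ln|\xi|}2\ge\kappa\, g(z)^2 . \qedhere
\]
\end{proof}

In particular, $g$ is continuous on $\mathbb{C}$.
For $t>0$, the set $G_t=\{g>t\}\cup\{\infty\}$ is a domain with Green function $g-t$, and its closure lies in $G$.
Let $\mu_t$ be its harmonic measure at $\infty$. This is a probability measure on $\{g=t\}$, and
\begin{equation}\label{eq-pot}
\int\ln|z-y|\,d\mu_t(y)=\max(g(z),t),\qquad z\in\mathbb{C}.
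\end{equation}
Integrals over $G_t$ or $\mathbb{C}$ are taken with respect to area.

\begin{lemma}\label{lm-upper}
Let $P\in\mathcal{P}(D,E)$ have degree $n$, and put $u_P=\ln|P|-ng$. Then for $s>0$
\[
\frac1\pi\int_{G_s}|\nabla u_P|^2\le 2n\ln\frac1{\kappa s^2}+2n^2s .
\]
\end{lemma}

\begin{proof}
Put $\delta=\kappa s^2$. For each root $\alpha$ of $P$, let $\nu_\alpha$ be the uniform probability measure on the circle $|z-\alpha|=\delta$, and let $\nu=\sum_\alpha\nu_\alpha$.
By Lemma~\ref{lm-green}, the discs $|z-\alpha|\le\delta$ lie in $\{g\le s\}$.
By \eqref{eq-pot}, the signed measure $\chi=\nu-n\mu_s$ has the potential
\[
U(z)=\int\ln|z-y|\,d\chi(y)=\sum_\alpha\ln\max(|z-\alpha|,\delta)-n\max(g(z),s).
\]
Thus $U=u_P$ on $G_s$.
The function $U$ is Lipschitz, and $\Delta U=2\pi\chi$. Since $\chi$ has total mass zero, $U=O(|z|^{-1})$ and $\nabla U=O(|z|^{-2})$ at infinity.
Green's formula and \eqref{eq-pot} give
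\[
\frac1{2\pi}\int_{\mathbb{C}}|\nabla U|^2=-\int U\,d\chi
=n^2s-\iint\ln|z-y|\,d\nu(z)\,d\nu(y).
\]
In the double integral, a pair $(\nu_\alpha,\nu_\alpha)$ contributes $\ln\delta$.
A pair $(\nu_\alpha,\nu_\beta)$ with $\alpha\ne\beta$ contributes at least $\ln|\alpha-\beta|$, by subharmonicity.
The discriminant of $P$ is a nonzero integer, so the double integral is at least $n\ln\delta$.
\end{proof}

\begin{lemma}\label{lm-lower}
Let $F$ be holomorphic in $G$, with $F(z)=bz^{-k}+O(|z|^{-k-1})$ at infinity, where $k\ge1$. Then for $s>0$
\[
\frac1\pi\int_{G_s}|F'|^2\ge k\,|b|^2e^{-2ks}.
\]
\end{lemma}

\begin{proof}
We may assume $b\ne0$. Put
\[
A(t)=\frac1\pi\int_{G_t}|F'|^2,\qquad B(t)=\int|F|^2\,d\mu_t .
\]
Since $\Delta|F|^2=4|F'|^2$ and $F(\infty)=0$, the Poisson--Jensen formula gives
\begin{equation}\label{eq-PJ}
B(t)=\frac2\pi\int_{G_t}(g-t)|F'|^2=2\int_t^\infty A(y)\,dy .
\end{equation}
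The function $\ln|F|+kg$ is subharmonic in $G$, including the point $\infty$, where it equals $\ln|b|$.
Hence $h=|F|^2e^{2kg}$ is subharmonic too.
Its harmonic means $\int h\,d\mu_t=e^{2kt}B(t)$ are therefore at least $h(\infty)=|b|^2$, and they do not increase with $t$.
The function $A$ does not increase either. So for $t>s$ we obtain from \eqref{eq-PJ}
\[
2(t-s)A(s)\ge B(s)-B(t)\ge\big(1-e^{-2k(t-s)}\big)B(s).
\]
Letting $t\to s$ gives $A(s)\ge kB(s)\ge k|b|^2e^{-2ks}$.
\end{proof}

\subsection{Proof of Theorem \ref{thm-main} and Corollary \ref{cor-all}}

We may assume that $D$ is an integer. Let $P_1,\dots,P_J\in\mathcal{P}(D,E)$ be distinct, and put
\[
M=JD,\qquad s=\frac1{2M}.
\]
Let $n_{ij}$ be the number of roots of $P_i$ in $E_j$, and put $\ell_j(\mathbf{a})=\sum_i a_in_{ij}$. Define
\[
q(\mathbf{a})=\frac1D\sum_{j=1}^m\ell_j(\mathbf{a})^2+\frac1\pi\int_{G_s}\Big|\nabla\sum_{i=1}^Ja_iu_{P_i}\Big|^2 .
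\]
By Lemma~\ref{lm-upper},
\begin{equation}\label{eq-diag}
q(\mathbf{e}_i)\le W:=D\big(4\ln(2JD)+2\ln(1/\kappa)+2\big).
\end{equation}

We apply Lemma~\ref{lm-det} to the sequence of forms
\[
\ell_1,\ \dots,\ \ell_m,\ \sigma_1,\ \frac{\sigma_2}2,\ \dots,\ \frac{\sigma_M}M .
\]
Since $\sigma_0=\ell_1+\dots+\ell_m$, Lemma~\ref{lm-newton} shows that their only common zero is the origin and that condition~a) holds.
For the forms $\ell_j$, condition~b) holds with the constant $1/D$.

Now let $\mathbf{a}\in\mathbb{R}^J$ satisfy $\ell_1(\mathbf{a})=\dots=\ell_m(\mathbf{a})=0$. Fix points $z_j\in E_j$ and put
\[
F(z)=\sum_{j=1}^m\sum_{i=1}^Ja_i\sum_{\substack{P_i(\alpha)=0\\ \alpha\in E_j}}\ln\frac{z-\alpha}{z-z_j}.
\]
Each logarithm is the branch that is holomorphic in the simply connected domain $G^{(j)}$ and vanishes at $\infty$. So $F$ is holomorphic in $G$.
The contributions of the points $z_j$ cancel, and $\sigma_0(\mathbf{a})=0$. Therefore
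\[
\operatorname{Re}F=\sum_{i=1}^Ja_iu_{P_i}\quad\text{in }G,\qquad
F(z)=-\sum_{k\ge1}\frac{\sigma_k(\mathbf{a})}k\,z^{-k}\quad\text{near }\infty .
\]
Recall that $|\nabla\operatorname{Re}F|=|F'|$. If moreover $\sigma_1(\mathbf{a})=\dots=\sigma_{k-1}(\mathbf{a})=0$ and $k\le M$, then Lemma~\ref{lm-lower} gives
\[
q(\mathbf{a})\ge ke^{-2ks}\Big(\frac{\sigma_k(\mathbf{a})}k\Big)^2\ge\frac ke\Big(\frac{\sigma_k(\mathbf{a})}k\Big)^2 .
\]
So for the form $\sigma_k/k$, condition~b) holds with the constant $k/e$.

Suppose that $m'\le m$ of the $J$ indices in $\mathcal{T}$ belong to the forms $\ell_j$.
The others correspond to $J-m'$ distinct positive integers $k$, whose product is at least $(J-m')!\ge J!\,J^{-m}$.
Lemma~\ref{lm-det} and the inequality $J!\ge(J/e)^J$ give
\[
W^J\ge(DJ)^{-m}\,J!\,e^{-J}\ge(DJ)^{-m}\big(J/e^2\big)^J,
\]
that is,
\begin{equation}\label{eq-J}
J\le e^2(DJ)^{m/J}\,W .
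\end{equation}
If $N(D,E)>60D\ln D$, we can take $J=\lceil60D\ln D\rceil$.
By \eqref{eq-diag}, the right-hand side of \eqref{eq-J} is then $(8e^2+o(1))D\ln D$, where the term $o(1)$ depends only on $D$, $m$ and $\kappa$.
Since $8e^2<60$, this is impossible for $D\ge D_0(m,\kappa)$.
Finally, $\Omega(D,E)\le D\,N(D,E)$. Theorem~\ref{thm-main} is proved.

\medskip

We turn to Corollary~\ref{cor-all}. By Theorem~\ref{thm-main}, $N(y,E)\ll_E y\ln(2+y)$ for all $y>0$.
Let $P$ run over all monic irreducible integer polynomials with roots in $E$. For $t>0$,
\[
\sum_Pe^{-t\deg P}=t\int_0^\infty N(y,E)e^{-ty}\,dy\ll_E t^{-1}\ln(2+t^{-1}).
\]
By unique factorization, the number in the corollary is at most
\[
e^{tn}\prod_P\big(1-e^{-t\deg P}\big)^{-1}
=\exp\Big(tn+\sum_{j\ge1}\frac1j\sum_Pe^{-jt\deg P}\Big).
\]
The double sum is $O_E(t^{-1}\ln(2+t^{-1}))$. It remains to take $t=\sqrt{(\ln n)/n}$.

\section{Proving Theorems \ref{thm-window}, \ref{thm-metric} and \ref{thm-dim}}\label{sec-int}

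\subsection{Vectors attached to polynomials}

Let $I$ be a closed interval with centre $c$ and length $4e^\gamma\ge1$; the number $\gamma$ may have either sign.
Write each $\alpha\in I$ as $\alpha=c+2e^\gamma\cos\vartheta_\alpha$ with $0\le\vartheta_\alpha\le\pi$.
For a monic squarefree $P\in\mathbb{Z}[z]$ with all roots in $I$, and for $0<s<1$, put
\[
t_k(P)=\sum_{P(\alpha)=0}2\cos k\vartheta_\alpha,\qquad
\mathbf{v}_s(P)=\Big(\frac{t_k(P)\,e^{-ks}}{\sqrt{2k}}\Big)_{k\ge1}\in\ell^2 .
\]
For $k\ge1$, the quantity $2\cos k\vartheta_\alpha$ is a real polynomial in $\alpha$ of the form
\begin{equation}\label{eq-cheb}
2\cos k\vartheta_\alpha=e^{-k\gamma}\alpha^k+(\text{terms of lower degree}),
\end{equation}
whose coefficients depend only on $k$ and $I$.

\begin{lemma}\label{lm-gram}
Let $P$ and $Q$ be coprime polynomials as above, of degrees $n$ and $n'$. Then
\begin{align}
\|\mathbf{v}_s(P)\|^2&\le(\gamma+2s)n^2+2n\ln(1/s),\label{eq-norm}\\
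\langle\mathbf{v}_s(P),\mathbf{v}_s(Q)\rangle&\le(\gamma+2s)nn',\label{eq-angle}\\
\sum_{k=1}^{4n}t_k(P)^2&\ge2n^2 .\label{eq-fejer}
\end{align}
\end{lemma}

\begin{proof}
For $\alpha,\beta\in I$ put $\psi_\pm=\vartheta_\alpha\pm\vartheta_\beta$. Then
\[
L(\alpha,\beta):=\sum_{k\ge1}\frac{2\cos k\vartheta_\alpha\cos k\vartheta_\beta}{k}\,e^{-2ks}
=-\ln\big|1-e^{-2s+i\psi_+}\big|-\ln\big|1-e^{-2s+i\psi_-}\big| .
\]
We use the identities
\[
\big|1-e^{-2s+i\psi}\big|^2=4e^{-2s}\Big(\sinh^2s+\sin^2\frac\psi2\Big),\qquad
|\alpha-\beta|=4e^\gamma\Big|\sin\frac{\psi_+}2\sin\frac{\psi_-}2\Big| .
\]
Together with $4e^\gamma\ge1$, they give
\[
L(\alpha,\beta)\le\gamma+2s-\ln\max\big(s^2,|\alpha-\beta|\big).
\]
The left-hand sides of \eqref{eq-norm} and \eqref{eq-angle} are the sums of $L(\alpha,\beta)$ over the corresponding pairs of roots.
Both inequalities follow, because the discriminant of $P$ and the resultant of $P$ and $Q$ are nonzero integers.

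The Fej\'er kernel $\sum_{|k|\le4n}(1-\frac{|k|}{4n})e^{ik\psi}$ is nonnegative and equals $4n$ at $\psi=0$.
Sum it over the differences of all ordered pairs of the $2n$ angles $\pm\vartheta_\alpha$. This gives
\[
(2n)^2+2\sum_{k=1}^{4n}t_k(P)^2\ge2n\cdot4n,
\]
which is \eqref{eq-fejer}.
\end{proof}

We will need the following standard quantitative form of Theorem~\ref{thm-classical}\,A.

\begin{lemma}\label{lm-schur}
Let $0<\eta\le1$. At most $16\eta^{-1}\ln(16/\eta)$ algebraic integers lie totally in an interval of length $4-\eta$.
\end{lemma}

\begin{proof}
Here $\gamma\le-\eta/4$. Let $P$ be any finite product of distinct minimal polynomials with roots in the interval, and let $n=\deg P$.
With $s=\eta/16$, the inequality \eqref{eq-norm} gives $0\le-\eta n^2/8+2n\ln(16/\eta)$.
\end{proof}

\subsection{Intervals slightly longer than four}

\begin{lemma}\label{lm-rank}
Let $K$ be an integer with $D\le K\le D^2$, and let $|I|=4e^{1/K}$.
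Then the vectors $(t_1(P),\dots,t_K(P))$ with $P\in\mathcal{P}(D,I)$ span a space of dimension at most $C_1D\ln D$, where $C_1$ is absolute.
\end{lemma}

\begin{proof}
Take $P_1,\dots,P_J\in\mathcal{P}(D,I)$ whose vectors are linearly independent. We may assume $J\ge D$.
By \eqref{eq-cheb}, the form $\sum_ia_it_k(P_i)$ is a linear combination of $\sigma_0,\dots,\sigma_k$.
Hence the only common zero of
\[
\sigma_0,\ \sigma_1,\ \frac{\sigma_2}2,\ \dots,\ \frac{\sigma_K}K
\]
is the origin. We apply Lemma~\ref{lm-det} to these forms and to
\[
q(\mathbf{a})=\frac{\sigma_0(\mathbf{a})^2}D+\Big\|\sum_{i=1}^Ja_i\mathbf{v}_{1/K}(P_i)\Big\|^2 .
\]
Condition~a) holds by Lemma~\ref{lm-newton}. For $\sigma_0$, condition~b) holds with the constant $1/D$.
If $\sigma_0(\mathbf{a})=\dots=\sigma_{k-1}(\mathbf{a})=0$, then by \eqref{eq-cheb} the $k$-th coordinate of $\sum_ia_i\mathbf{v}_{1/K}(P_i)$ equals $e^{-2k/K}\sigma_k(\mathbf{a})/\sqrt{2k}$.
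So for $\sigma_k/k$, condition~b) holds with the constant $k/(2e^4)$.

By \eqref{eq-norm}, $q(\mathbf{e}_i)\le D+3D^2/K+2D\ln K\le4D+4D\ln D$. Lemma~\ref{lm-det} gives
\[
(4D+4D\ln D)^J\ge(DJ)^{-1}J!\,(2e^4)^{-J}\ge(DJ)^{-1}\big(J/(2e^5)\big)^J .
\]
Since $(DJ)^{1/J}\le J^{2/J}\le e$, we obtain $J\ll D\ln D$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-window}]
First let $D$ exceed a large absolute constant $D_1$, and consider only the polynomials $P\in\mathcal{P}(D,I)$ of degree greater than $D/2$. Put
\[
K=\lceil1/w(D)\rceil,\qquad s=\frac{\ln D}K .
\]
Then $4D\le K\le D^2$ and $e^{-8Ds}\ge\frac12$.
Since $4e^{1/K}\ge4+w(D)$, we may enlarge $I$ and assume that $\gamma=1/K$.
Let $\mathbf{x}(P)\in\mathbb{R}^K$ consist of the first $K$ coordinates of $\mathbf{v}_s(P)$.
By Lemma~\ref{lm-rank}, all these vectors lie in a space of dimension at most
\[
r=\lceil C_1D\ln D\rceil .
\]

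If $n=\deg P$, then \eqref{eq-fejer} gives
\begin{equation}\label{eq-long}
\|\mathbf{x}(P)\|^2\ge\frac{e^{-8ns}}{8n}\cdot2n^2\ge\frac D{16}.
\end{equation}
Since $|t_k(P)|\le2D$, the truncation changes an inner product by at most
\[
\sum_{k>K}\frac{2D^2}k\,e^{-2ks}\le\frac{2D^2}K\cdot\frac{e^{-2Ks}}{2s}=\frac1{\ln D}.
\]
So for $P\ne Q$, the inequality \eqref{eq-angle} gives
\begin{equation}\label{eq-small}
\langle\mathbf{x}(P),\mathbf{x}(Q)\rangle\le\frac{3D^2\ln D}K+\frac1{\ln D}\le\frac{4D^{1/3}}{\ln D}.
\end{equation}
By \eqref{eq-long} and \eqref{eq-small}, the normalized vectors have pairwise inner products at most $64D^{-2/3}/\ln D$.
For large $D$ this is less than $\frac18r^{-2/3}$.
By Lemma~\ref{lm-code}, fewer than $4r$ polynomials in $\mathcal{P}(D,I)$ have degree greater than $D/2$.

The function $w$ decreases, so the same bound applies with $D$ replaced by each $D/2^j>D_1$.
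The polynomials of degree at most $D_1$ contribute $O(1)$, because an integer translation moves $I$ into $[0,6]$.
Summation gives $N(D,I)\ll D\ln D$ for all $D\ge2$.

Finally, translate a polynomial of span at most $4$ by an integer so that its least root lies in $[0,1)$.
All its roots then lie in one of the intervals $[jw,(j+1)w+4]$, where $w=w(D)$ and $0\le j\le1/w$.
So the number of such polynomials is $O(w^{-1}D\ln D)=O(D^{8/3}\ln^3D)$.
\end{proof}

\subsection{Proof of Theorems \ref{thm-metric} and \ref{thm-dim}. Final steps}

Let $P$ be a monic irreducible integer polynomial with only real roots, the least being $a$ and the greatest $b\le a+4$.
The roots of $P$ lie in $I_x$ exactly when $x$ belongs to
\[
S_P:=[b-4,a].
\]
By Theorem~\ref{thm-window}, every interval $T$ of length $w(D)$ satisfies
\begin{equation}\label{eq-local}
\#\{P:\deg P\le D,\ S_P\cap T\ne\varnothing\}\ll D\ln D .
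\end{equation}

Let $0<\eta\le1$. If $x\in S_P$ and $|S_P|\ge2\eta$, then all roots of $P$ lie in $[x+\eta,x+4]$, or they all lie in $[x,x+4-\eta]$.
Lemma~\ref{lm-schur} therefore gives
\begin{equation}\label{eq-split}
\Omega(D,I_x)\le\frac{32}\eta\ln\frac{16}\eta+D\cdot\#\{P:\deg P\le D,\ x\in S_P,\ |S_P|<2\eta\}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm-metric}]
By \eqref{eq-local}, only $O(D^{8/3}\ln^3D)$ of the intervals $S_P$ with $\deg P\le D$ meet $[0,1]$.
Integrating \eqref{eq-split}, we get
\[
\int_0^1\Omega(D,I_x)\,dx\ll\eta^{-1}\ln(16/\eta)+\eta\,D^{11/3}\ln^3D .
\]
The choice $\eta=D^{-11/6}/\ln D$ gives \eqref{eq-mean}.

By \eqref{eq-mean}, the set of $x\in[0,1]$ with $\Omega(2^j,I_x)>2^{11j/6}j^4$ has measure $O(j^{-2})$.
The function $\Omega(D,I_x)$ is nondecreasing in $D$ and has period~$1$ in $x$. So the Borel--Cantelli lemma gives the stated bound on $\Omega$ for almost all $x$.
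At most $2^{1-j}\Omega(2^j,I_x)$ of the minimal polynomials have degree in $(2^{j-1},2^j]$, and summation over $j$ gives the bound on $N$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-dim}]
Fix $\lambda$ with $5/3<\lambda<\theta$, and put
\[
X(D)=\{x\in[0,1]:\Omega(D,I_x)\ge D^\lambda\},\qquad \eta(D)=D^{-\lambda}\ln^2D .
\]
Take $\eta=\eta(D)$ in \eqref{eq-split}. For large $D$, the first term on the right is at most $D^\lambda/2$.
So every $x\in X(D)$ lies in at least $D^{\lambda-1}/2$ intervals $S_P$ with $\deg P\le D$ and $|S_P|<2\eta$.
Cut the line into half-open cells of length $\eta$; each such $S_P$ meets at most three cells.
With \eqref{eq-local}, this proves the following statement for large $D$.
\begin{itemize}
\item[$(*)$] If $T$ is an interval of length $w(D)$, then $X(D)\cap T$ can be covered by $O(D^{2-\lambda}\ln D)$ intervals of length $\eta(D)$.
\end{itemize}
By periodicity, it is enough to consider $x\in[0,1]$.

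If $\overline\omega(x)\ge\theta$, then $x\in X(2^j)$ for infinitely many $j$.
By $(*)$, the set $X(D)$ is covered by $O(D^{11/3-\lambda}\ln^3D)$ intervals of length $D^{-\lambda}\ln^2D$.
The sum of the $\tau$-th powers of these lengths over all $D=2^j$ converges when $\tau>\frac{11}{3\lambda}-1$.
Letting $\lambda\to\theta$ gives the first inequality.

If $\underline\omega(x)\ge\theta$, then $x$ belongs to $Y(R)=\bigcap_{D\ge R}X(D)$ for all large integers $R$.
Fix $\tau>(2-\lambda)/(\lambda-5/3)$, and note that
\[
w(D)/\eta(D)=D^{\lambda-5/3}(\ln D)^{-4}.
\]
If $R$ is large, then for all $D\ge R$ this ratio is at least $2$, and the number of intervals in $(*)$ is at most $(w(D)/\eta(D))^\tau$.
Define $R=R_1<R_2<\cdots$ by $w(R_{j+1})=\eta(R_j)$, and put $w_j=w(R_j)$. Then $w_j\to0$.

By $(*)$, the part of $Y(R)$ in any interval of length $w_j$ is covered by at most $(w_j/w_{j+1})^\tau$ intervals of length $w_{j+1}$.
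By induction, $Y(R)$ is covered by at most $\lceil1/w_1\rceil(w_1/w_j)^\tau$ intervals of length $w_j$.
Hence $\dim Y(R)\le\tau$. Taking the countable union over $R$ and letting $\lambda\to\theta$ gives the second inequality.
\end{proof}

\end{document}
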